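\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\rP}{\mathrm P}
\newcommand{\rE}{\mathrm E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\ep}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\av}{\langle\lambda\rangle}
\newcommand{\ol}{\overline}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title{On the Langevin equation with random friction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Langevin equation; Smoluchowski--Kramers approximation; stochastic homogenization; invariance principle}
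\subjclass[2020]{35B27, 35Q84, 60F17, 60K37}

\begin{abstract}
We consider the Langevin equation with a random friction coefficient and a noise that need not satisfy the fluctuation--dissipation relation. In three or more dimensions, for media of arbitrary contrast with short range dependence and cubic symmetry, we prove an almost sure invariance principle at every sufficiently small positive mass. The convergence is uniform in the mass, and the effective diffusivity tends to that of the Smoluchowski--Kramers limit. For constant noise we obtain the same conclusion at large mass, with a different limiting diffusivity. Earlier results assumed periodicity or thermal equilibrium, or removed the mass before homogenizing.
\end{abstract}
\maketitle

\section{Introduction}

\noindent We study the long time behavior of a particle of mass $\mu$ which moves in $\R^n$ according to
\begin{equation}\label{lv}
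\mu\ddot x=b(x)-\lam(x)\dot x+\sigma(x)\dot W,
\end{equation}
when the force $b$, the friction $\lam>0$ and the noise coefficient $\sigma$ are random fields.

On bounded time intervals, the solutions of \eqref{lv} converge as $\mu\to0$ to the diffusion with generator
\begin{equation}\label{L0}
\cL^0u=\frac{1}{2\lam}a_{ij}\Big(\frac{u_{x_i}}{\lam}\Big)_{x_j}+\frac{b_i}{\lam}u_{x_i},\qquad a=\sigma\sigma^t .
\end{equation}
This is the Smoluchowski--Kramers approximation with variable friction; see Freidlin and Hu \cite{FH}, Hottovy, McDaniel, Volpe and Wehr \cite{HMVW}, and Ishii, Souganidis and Tran \cite{IST}. One of the applications in \cite{FH} is to rapidly oscillating friction,
\begin{equation}\label{model}
\mu\ddot x=-\lam(x/\ep)\dot x+\dot W .
\end{equation}
There the mass is removed first, and the resulting diffusion is homogenized afterwards. We ask whether the particle itself, whose mass is positive, behaves as this procedure predicts. After a change of scale, this is a question about \eqref{lv} with mass $\mu/\ep^2$ on time intervals of length $\ep^{-2}$.

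For $n=1$ the question can be answered by integrating \eqref{model} once. In higher dimensions the cases $\mu=0$ and $\mu>0$ are of a different nature. The first is a reversible diffusion. In the second, the local temperature $1/(2\lam)$ varies in space and no invariant measure is known. The process is degenerate and not reversible, and the disorder is not small.

Our main result (Theorem~\ref{small}) is that, for $n\geq3$ and for media with short range dependence and cubic symmetry, homogenization survives the addition of a small mass. If $\cL^0$ homogenizes, then for every small $\mu>0$ and almost every medium the rescaled solution of \eqref{lv} converges to a Brownian motion. The convergence is uniform in $\mu$, and the effective diffusivity is continuous at $\mu=0$. Thus the small mass limit commutes with the long time limit. The hypothesis on $\cL^0$ holds for \eqref{model} whatever the contrast of $\lam$.

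The second result (Theorem~\ref{large}) treats large masses. It shows that the prediction of the Smoluchowski--Kramers approximation for \eqref{model}, which is correct when $\mu\ll\ep^2$, is wrong when $\ep^2\ll\mu\ll1$ (Corollary~\ref{joint}).

At positive mass, homogenization is known in periodic media (Hairer and Pavliotis \cite{HP}; see Hu and Spiliopoulos \cite{HS} for variable friction). It is also known in random media at thermal equilibrium, where the Gibbs measure is available (Papanicolaou and Varadhan \cite{PV2}). In the absence of an invariant measure, the closest results are those of Bricmont and Kupiainen \cite{BK} and Sznitman and Zeitouni \cite{SZ}; see also \cite{BZ,Fe}. They concern small isotropic perturbations of the simple random walk and of Brownian motion for $n\geq 3$, and do not apply to \eqref{lv}.

From \cite{BK,SZ} we take the induction on scales which tolerates a bad region, and the separate control of traps. As in \cite{BZ}, we deal with exit distributions before dealing with time. We do not expand around Brownian motion. The gain from one scale to the next comes from a concentration inequality, combined with hitting estimates and large scale H\"older estimates. These tools are familiar from quantitative homogenization \cite{AL,ArL,AS,GO}. The induction needs only qualitative information at one scale, and the small mass limit supplies it.

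We do not treat $n=2$, intermediate masses, media without symmetry, or friction that vanishes as in \cite{FHW,IST}.

\subsection*{Organization of the paper}
Section~2 contains the assumptions and the statements. Section~3 collects estimates that hold in every realization of the medium. In Section~4 we deduce the main results from an estimate on exit distributions, which is proved by induction in Section~5. Section~6 provides the starting point of the induction.

\subsection*{Terminology and notation}
The law of the medium is $\PP$, with expectation $\EE$. In a fixed medium, $\rP_z$ and $\rE_z$ refer to the particle started from the \emph{state} $z=(x,p)$, where $p=\mu\dot x$ is the momentum. A state is said to be in $A\subset\R^n$ if $x\in A$, and $\osc_Au$ is the oscillation of $u$ over all states in $A$. The exit time of the position from an open ball $B=B(y,R)$ is $\tau_B=\tau(y,R)$. A \emph{dyadic} number is a positive integer power of $2$.

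The constants $C,c>0$ may change from line to line. They never depend on the realization of the medium, on the mass, or on the truncation level $h$ of Section~3. Suprema of Borel quantities over states or balls are universally measurable, and we do not comment on this again.

\section{The assumptions and the results}

\subsection*{The medium}
Throughout, $n\geq3$. Let $\omega=(\omega_j)_{j\in\Z^n}$ be independent and identically distributed, with values in a Polish space. The coefficients $\lam,\sigma,b$ are Borel functions of $(x,\omega)$ and are smooth in $x$. For some constants $0<\theta\leq1$ and $\Theta\geq2\sqrt n$ we assume that
\begin{equation}\label{a1}
\theta\leq\lam\leq\Theta,\qquad \theta I\leq a\leq\Theta I,\qquad |b|\leq\Theta,
\end{equation}
\begin{equation}\label{a2}
\lam,\ D\lam,\ \sigma,\ b\ \text{ are Lipschitz continuous in $x$ with constant }\Theta,
\end{equation}
\begin{equation}\label{a3}
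\left\{\begin{minipage}{0.8\textwidth}
translating $\omega$ by $j\in\Z^n$ translates the coefficients by $j$, and their values at $x$ depend only on the $\omega_j$ with $|j-x|\leq\Theta$,
\end{minipage}\right.
\end{equation}
and that, for every signed permutation matrix $Q$,
\begin{equation}\label{a4}
\big(\lam(Q\,\cdot),\,Q^ta(Q\,\cdot)Q,\,Q^tb(Q\,\cdot)\big)\ \text{ has the same law as }\ (\lam,a,b).
\end{equation}
A smoothed random checkerboard is an example. We write \eqref{lv} as
\begin{equation}\label{sys}
dx_t=\frac{p_t}{\mu}\,dt,\qquad dp_t=\Big(b(x_t)-\frac{\lam(x_t)}{\mu}p_t\Big)dt+\sigma(x_t)\,dW_t,
\end{equation}
and denote the generator of $z_t=(x_t,p_t)$ by $\cL^\mu$. For $\mu=0$, $x_t$ is the diffusion generated by \eqref{L0} and $p_t\equiv0$.

\subsection*{Small mass}
We assume that $\cL^0$ homogenizes in the following qualitative sense.

\smallskip\noindent
(H) \emph{For every $\delta>0$ and every harmonic polynomial $\phi$, the following hold with $\PP$-probability tending to $1$ as $R\to\infty$.}
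\begin{itemize}
\item[(a)] \emph{Some solution of $\cL^0u=0$ in $B(0,R)$ satisfies $|u-\phi(\cdot/R)|\leq\delta$ there.}
\item[(b)] \emph{Every solution $u:B(0,R)\to[0,1]$ of $\cL^0u=0$ is within $\delta$ of a harmonic function on $B(0,R/2)$.}
\end{itemize}

If $b=0$ and $a(x)$ is a scalar multiple of $I$, then $\cL^0u=0$ reads $\operatorname{div}(\lam^{-1}Du)=0$. In this case (H) follows from classical homogenization \cite{JKO} and the De Giorgi--Nash estimates, the effective matrix being scalar by \eqref{a4}. So (H) holds for \emph{every} friction and every scalar noise coefficient allowed by \eqref{a1}--\eqref{a4}.

Let $d(S,\mu)$ be the Prokhorov distance, on $C([0,\infty);\R^n)$, between the $\rP_{(0,0)}$-law of $t\mapsto S^{-1}x_{S^2t}$ and the law of $\bar a(\mu)^{1/2}W$, with $\bar a(\mu)$ as below.

\begin{thm}\label{small}
Assume \eqref{a1}--\eqref{a4} and \emph{(H)}. There exist $\mu_0>0$ and deterministic numbers $\bar a(\mu)\in(0,\infty)$, $0\leq\mu\leq\mu_0$, with the following properties.

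\emph{(i)} For each $\mu\in[0,\mu_0]$, for $\PP$-almost every $\omega$ and every initial state, the process $t\mapsto S^{-1}x_{S^2t}$ converges in law to $\bar a(\mu)^{1/2}W$ as $S\to\infty$.

\emph{(ii)} $\sup_{0\leq\mu\leq\mu_0}\EE\,d(S,\mu)\to0$ as $S\to\infty$.

\emph{(iii)} $\bar a(\mu)\to\bar a(0)$ as $\mu\to0$.
\end{thm}

\subsection*{Large mass}
Set $\av=\EE\int_{[0,1]^n}\lam\,dx$.

\begin{thm}\label{large}
Assume \eqref{a1}--\eqref{a4}, $\sigma=I$ and $b=0$. There exist $\mu_0>0$ and deterministic numbers $\bar a(\mu)\in(0,\infty)$ such that assertion \emph{(i)} of Theorem~\ref{small} holds for every $\mu\geq1/\mu_0$. Moreover,
\[
\lim_{S\to\infty}\sup_{\mu\geq1/\mu_0}\EE\,d(S\sqrt\mu,\mu)=0\qquad\text{and}\qquad\lim_{\mu\to\infty}\bar a(\mu)=\av^{-2}.
\]
\end{thm}

When $\sigma=I$ and $b=0$, it is classical that $\bar a(0)=\bar k/\av$, where $\bar k$ is the effective conductivity of $1/\lam$. The dual variational principle \cite{JKO} gives $1/\bar k\leq\av$, with equality only if $\lam e$ is curl free for every constant vector $e$. Hence $\bar a(0)>\av^{-2}$ unless $\lam$ is constant. The change of scale \eqref{scale} below now gives the following.

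\begin{cor}\label{joint}
Let $\lam$ satisfy \eqref{a1}--\eqref{a4}, and let $x$ solve \eqref{model}, starting at rest from the origin. Let $\mu,\ep\to0$. The law of $x$ given $\omega$ converges, in $\PP$-probability, to that of a Brownian motion with covariance
\[
\frac{\bar k}{\av}\,I\quad\text{if }\ \mu/\ep^2\to0,\qquad\qquad\frac1{\av^2}\,I\quad\text{if }\ \mu/\ep^2\to\infty .
\]
The two limits differ unless $\lam$ is constant.
\end{cor}

\section{Estimates that hold in every medium}

If $z_t$ solves \eqref{sys}, then $s^{-1}z_{s^2t}$ solves \eqref{sys} with mass and coefficients
\begin{equation}\label{scale}
\mu/s^2,\qquad\lam(s\,\cdot),\qquad\sigma(s\,\cdot),\qquad s\,b(s\,\cdot).
\end{equation}
This allows us to prove both theorems at once. With $\mu_1\in(0,1)$ fixed in Lemma~\ref{steer}, a \emph{system} is a medium together with a mass, of one of two types:
\begin{itemize}
\item[(I)] the medium satisfies \eqref{a1}--\eqref{a4}, and $0\leq\mu\leq\mu_1$;
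\item[(II)] $\sigma=I$, $b=0$, the friction is $\lam(k\,\cdot)$ for an integer $k\geq2$, and $\mu_1/2\leq\mu\leq\mu_1$.
\end{itemize}
Grouping the $\omega_j$ into cubes of side $k$ shows that a medium of type II satisfies \eqref{a1}, \eqref{a3} and \eqref{a4}. A large mass $\mu$ in Theorem~\ref{large} corresponds to the system of type II obtained from \eqref{scale} with $s=k=\lceil(\mu/\mu_1)^{1/2}\rceil$.

A state is \emph{slow} if $|p|\leq M\sqrt\mu$, where $M\geq1$ is given by the next lemma. This notion is invariant under \eqref{scale}. Let $\varsigma$ be the first time at which $z_t$ is slow.

\begin{lem}\label{mom}
Assume \eqref{a1} and $0<\mu\leq1$. If $M=M(n,\theta,\Theta)$ is large, then:

\emph{(i)} $|p_{t\wedge\varsigma}|$ is a supermartingale, and $\rE_z\varsigma+\rE_z\sup_{t\leq\varsigma}|x_t-x|\leq C|p|$.

\emph{(ii)} If $z$ is slow, then $\rE_z|p_t|^q\leq C_q\mu^{q/2}$ for $q\geq2$, and $\rE_z\sup_{t\leq T}|p_t|^6\leq C_T\mu^2$.

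\emph{(iii)} If $e^{-\theta/\mu}\leq1/2$, then $\rP_z(\sup_{t\leq T}|p_t|\geq|p|+h)\leq C(1+T)e^{-ch^2}$ for all $T,h>0$.
\end{lem}

\begin{proof}
Before $\varsigma$, the drift of $|p_t|$ is at most $\Theta+n\Theta/(2|p_t|)-\theta|p_t|/\mu$, which is at most $-\theta|p_t|/(2\mu)$ if $M$ is large. Hence $\rE_z\int_0^\varsigma|\dot x_t|\,dt\leq2|p|/\theta$. Since $|\dot x_t|\geq1$ before $\varsigma$, (i) follows.

The drift of $|p_t|^q$ is at most $-\theta|p_t|^q/\mu+C_q\mu^{q/2-1}$. This and the Burkholder--Davis--Gundy inequality give (ii).

For (iii), let $N_t=\int_0^t(b\,ds+\sigma\,dW)$, fix an integer $i\geq0$, and put $\Gamma_t=\mu^{-1}\int_i^t\lam(x_s)\,ds$. An integration by parts gives
\[
p_t=e^{-\Gamma_t}\Big(p_i+N_t-N_i+\int_i^t(N_t-N_s)\,de^{\Gamma_s}\Big).
\]
Thus $|p_t|\leq e^{-\theta(t-i)/\mu}|p_i|+\zeta_i$ on $[i,i+1]$, where $\zeta_i$ is the oscillation of $N$ on that interval. Therefore $\sup_{t\leq T}|p_t|\leq|p|+3\max_{i\leq T}\zeta_i$, and each $\zeta_i$ has Gaussian tails.
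\end{proof}

We need the small mass approximation uniformly over the coefficients. The proof uses the corrector of \cite{IST}.

\begin{lem}\label{sk}
Let $x^\mu$ start from a slow state $(x,p)$, and let $x^0$ start from $x$ and be driven by the same $W$. Then $\rE\sup_{t\leq T}|x^\mu_t-x^0_t|^2\leq C_T\mu^{2/3}$ for $0<\mu\leq1$, uniformly over all coefficients satisfying \eqref{a1} and \eqref{a2}.
\end{lem}

\begin{proof}
Let $\psi(x,p)=x+\lam^{-1}p+(2\lam)^{-1}\big(p\cdot D(\lam^{-1})\big)p$. It\^o's formula gives
\[
d\psi(z_t)=\Big(\frac b\lam+\frac{aD(\lam^{-1})}{2\lam}+O\big(|p_t|+|p_t|^3/\mu\big)\Big)dt+\Big(\frac\sigma\lam+O(|p_t|)\Big)dW_t .
\]
The leading coefficients are those of $x^0$ and are Lipschitz continuous, and $\psi-x=O(|p|+|p|^2)$. Now use Lemma~\ref{mom}(ii) and Gronwall's inequality.
\end{proof}

\begin{lem}\label{steer}
There are $\mu_1,c_1>0$ such that the following holds for every system. Let $z$ be slow, let $|y-x|\leq1$, and let $\vartheta$ be the first time $t\geq1$ at which $z_t$ is slow. Then $\rE_z\vartheta\leq C$ and, with $\rP_z$-probability at least $c_1$,
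\begin{equation}\label{cycle}
\vartheta\leq2,\qquad|x_\vartheta-y|\leq\tfrac14,\qquad\sup_{t\leq\vartheta}|x_t-x|\leq2,\qquad\sup_{t\leq\vartheta}|p_t|\leq1 .
\end{equation}
Moreover, $\rE_z\tau_B\leq e^{CR}$ for every ball $B$ of radius $R\geq1$.
\end{lem}

\begin{proof}
The bound on $\rE_z\vartheta$ follows from Lemma~\ref{mom}. The diffusion $x^0$ is uniformly elliptic with bounded coefficients. By the support theorem \cite[Section I.8]{Ba}, it stays within $1/10$ of $x+t(y-x)$ for $0\leq t\leq1$ with probability at least $c$. For type I, Lemmas~\ref{mom} and \ref{sk} then give \eqref{cycle} if $\mu_1$ is small. We also require $M\sqrt{\mu_1}\leq1$ and $e^{-\theta/\mu_1}\leq1/2$.

For type II, compare with constant friction by Girsanov's theorem. The change of drift is bounded by $2\Theta/\mu_1$ as long as $|p_t|\leq1$, so \eqref{cycle} still has probability bounded below.

Finally, $3\lceil R\rceil$ consecutive occurrences of \eqref{cycle}, with $y=x+e_1$ each time, force an exit from $B$. This gives the last claim.
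\end{proof}

A particle with very large momentum leaves a given ball at once. To obtain estimates that are uniform over states, we use for $h\geq2$ the \emph{truncated process}, which follows \eqref{sys} except that $p_t$ is reset to $0$ whenever $|p_t|$ reaches $h$. It is a strong Markov process on $\{|p|<h\}$ with continuous position. Resets decrease $|p|$, so Lemma~\ref{mom}(i) and Lemma~\ref{steer} remain valid for it. The value $h=\infty$ refers to the original process.

For $B=B(y,R)$ let $H_Bf(z)=\rE_zf(z_{\tau_B})$. For a function $g$ on $\partial B$, let $\bar g$ be its classical harmonic extension. If $g$ is $1$-Lipschitz, then
\begin{equation}\label{half}
|\bar g(x)-\bar g(x')|\leq C(R|x-x'|)^{1/2}\quad\text{on }\ol B .
\end{equation}
Fix $C_0=C_0(n)\geq16$ so that every harmonic $v:B(y,R/8)\to[-1,2]$ satisfies
\begin{equation}\label{C0}
\osc_{\ol B(y,s)}v\leq C_0s/R\qquad\text{for }s\leq R/16 .
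\end{equation}
We compare the particle with Brownian motion through the quantities
\begin{align*}
\cD_h(B)&=R^{-1}\sup\big\{|H_Bg(z)-\bar g(x)|:\ g\text{ is $1$-Lipschitz on }\partial B\big\},\\
\cR_h(B)&=\sup\Big\{\Big(|H_Bf(z)-H_Bf(z')|-C_0\frac{|x-y|\vee|x'-y|}{R}\Big)_+:\ 0\leq f\leq1\Big\},
\end{align*}
and $\cE_h=\max(\cD_h,\cR_h)$. Here $f$ is a Borel function of position and momentum. The suprema run over all states $z,z'$ in $B$ if $h<\infty$, and over \emph{slow} states only if $h=\infty$. These quantities depend only on the coefficients in $\ol B$.

\begin{lem}\label{transfer}
Let $B$ have large radius $R$, and let $R^{0.55}\leq h\leq R^{0.75}$. From a slow state, $|p_t|$ reaches $h$ before $\tau_B$ with probability at most $2e^{-R}$. Moreover,
\[
|\cE_h(B)-\cE_\infty(B)|\leq CR^{-1/10}.
\]
\end{lem}

\begin{proof}
By Lemma~\ref{steer}, $\tau_B\leq T:=e^{(C+1)R}$ with probability at least $1-e^{-R}$. Since $h^2\geq R^{1.1}$, the first claim follows from Lemma~\ref{mom}(iii). Hence, from slow states, the exit laws of the two processes differ by at most $2e^{-R}$ in total variation.

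From any other state of the truncated process, apply the Markov property at $\varsigma\wedge\tau_B$. The mean displacement up to that time is at most $Ch$. By \eqref{half}, this adds at most $C(h/R)^{1/2}$ to $\cD$. For $\cR$ only states in $B(y,R/16)$ matter. From these, $\tau_B\leq\varsigma$ has probability at most $Ch/R$, and so at most $Ch/R$ is added to $\cR$.
\end{proof}

\section{Homogenization}

The constants $K,\eta,\Lambda$ below depend only on $n$ and are chosen in Section~5. For a given $h$, a ball is \emph{regular} if $\cD_h\leq\eta$ and $\cR_h\leq1/K$. For dyadic $r$ and $\ep\in(0,1)$, consider the statement
\[
\cH_h(r,\ep):\quad\left\{\begin{minipage}{0.72\textwidth}
with $\PP$-probability at least $1-\exp(-\log^4(1/\ep))$, we have $\cE_h(B(y,R))\leq\ep$ for all $y\in[0,r]^n$ and all dyadic $R\in[r,\Lambda r]$.
\end{minipage}\right.
\]
It becomes weaker as $\ep$ increases.

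The main theorems rest on three results. The first two are proved in Section~5, and the third at the end of this section.

\begin{thm}\label{exit}
Under the assumptions of Theorem~\ref{small}, respectively Theorem~\ref{large}, there exist $\mu_0,\delta\in(0,1)$ and $h_0,R_0\geq2$ with the following property. For each system corresponding to a mass $\mu\leq\mu_0$, respectively $\mu\geq1/\mu_0$, the statement $\cH_h(R,R^{-\delta})$ holds for all dyadic $R\geq R_0$ and all $h\in[h_0,R^{3/4}]$.
\end{thm}

Let $\tau^*(y,R)=\tau(y,\xi R)$, where $\xi$ is independent and uniform on $[1/2,1]$. Let $\mathcal P$ be the set of the polynomials $x_i$, $x_ix_j$ and $x_i^2-x_j^2$, $i\neq j$.

\begin{lem}\label{conc}
Let $h<\infty$ and $y\in\Z^n$, and let $r\geq\Theta$ and $R=\ell r$ be dyadic, with $\ell$ large. With $\tau^*=\tau^*(y,R)$, let
\[
F(z)=\rE_z\,\phi\big((x_{\tau^*}-y)/R\big),\ \ \phi\in\mathcal P,\qquad\text{or}\qquad F(z)=\gamma\,\rE_z\tau^*,\ \ \gamma>0 .
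\]
Let $\cA$ be an event, with $\PP(\cA)\geq3/4$, on which all balls centered in $B(y,2R)$ with dyadic radius in $[r,R]$ are regular. In the second case assume also that, on $\cA$, $\gamma\sup_z\rE_z\tau_B\leq(s/R)^2$ for all balls $B$ centered in $B(y,2R)$ with radius $s\in[r,R]$. If $m$ is a median of $F(y,0)$, then
\[
\PP\Big(\cA\cap\Big\{\sup_{|x-y|\leq nr}|F(z)-m|>C\ell^{-1/8}\Big\}\Big)\leq C\exp(-c\,\ell^{1/4}).
\]
In the first case one may take $m=0$.
\end{lem}

In the rest of this section the system is one of those in Theorem~\ref{exit}, and constants may depend on $\delta,h_0,R_0$. For a large dyadic $R$ we set
\[
L=\log R,\qquad\rho=\text{the largest dyadic number}\leq\exp(L^{1/3}),\qquad h=\rho^{2/3},
\]
and we work with the process truncated at this level unless we say otherwise.

\begin{lem}\label{traps}
Outside an event of probability at most $\exp(-L^{1.05})$, every ball centered in $B(0,R^4)$ with dyadic radius $s\in[\rho,R^3]$ satisfies $\cE_h\leq s^{-\delta}$, and
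\begin{equation}\label{crude}
e^{-L^{0.96}}S^2\leq\rE_z\tau(x,S)\leq e^{L^{0.96}}S^2\qquad\text{whenever }|x|\leq R^4/2\ \text{ and }\ \rho\leq S\leq R^2 .
\end{equation}
\end{lem}

We shall cut trajectories into pieces that are almost centered and almost isotropic. An \emph{$(r,\ep)$-step} from $z$ is a possibly randomized stopping time $T$ such that $\sup_{t\leq T}|x_t-x|\leq2r$ and the increment $Y=x_T-x$ satisfies
\[
|Y|\geq r/4,\qquad|\rE_zY|\leq\ep r,\qquad\big|\rE_z\big[Y\otimes Y-n^{-1}|Y|^2I\big]\big|\leq\ep r^2 .
\]
We use two kinds of steps, both measurable in $z$.
\begin{itemize}
\item If $\cD_h(B(x,r))\leq\ep$, then $\tau(x,r)$ is an $(r,C\ep)$-step from $z$.
\item If the estimate of Lemma~\ref{conc} holds for all $\phi\in\mathcal P$, then $\tau^*(y,R)$ is an $(R,C\ell^{-1/8})$-step from every state with $|x-y|\leq nr$.
\end{itemize}

\begin{lem}\label{clock}
Suppose that from every state in $B(y,S)$ there is an $(r,\ep)$-step $T$ with $A_1\rE_z|Y|^2\leq\rE_zT\leq A_2\rE_z|Y|^2$, and that $\chi=\ep S/r+r/S$ is small. Then, for every state at $y$,
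\[
(1-C\chi)A_1S^2\leq\rE_z\tau(y,S)\leq(1+C\chi)A_2S^2 .
\]
\end{lem}

\begin{proof}
Concatenate steps. A step that starts in $B(y,S)$ increases the mean of $|x_t-y|^2$ by $(1+O(\chi))\rE|Y|^2$. For the upper bound, stop at the end of the step during which the particle leaves $B(y,S)$. For the lower bound, stop after the first step that ends outside $B(y,S-2r)$; this occurs no later than $\tau(y,S)$. In both cases the final distance from $y$ is $S+O(r)$, and optional stopping gives the claim.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{small} and \ref{large}]
Put $\kappa=1/70$. All estimates below are uniform over the systems considered.

\emph{1. Steps of size $R$.} Apply Lemma~\ref{conc} on the event of Lemma~\ref{traps}, at every $y\in\Z^n\cap B(0,2R^3)$, with $r\in[R^{1/2},2R^{1/2})$ and $\gamma=e^{-L^{0.97}}R^{-2}$. Here $\ell^{-1/8}\leq CR^{-1/16}$, and $4\kappa<1/16$. We obtain a smaller event $\Omega_R$, with $\PP(\Omega_R^c)\leq\exp(-L^{1.04})$, on which the following holds. If $|x|\leq R^3$ and $y$ is a lattice point nearest to $x$, then $\tau^*=\tau^*(y,R)$ is an $(R,R^{-4\kappa})$-step from $z$, and
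\begin{equation}\label{step}
|\rE_z\tau^*-m_RR^2|\leq R^{2-4\kappa},\qquad\rE_z|Y|^2=\tfrac7{12}R^2+O(R).
\end{equation}
The number $m_RR^2$ is a median of $\rE_{(0,0)}\tau^*(0,R)$, and $7/12$ is the mean of $\xi^2$. By \eqref{crude},
\begin{equation}\label{mR}
\tfrac14e^{-L^{0.96}}\leq m_R\leq e^{L^{0.96}}.
\end{equation}
By \eqref{crude} and the Markov property, on $\Omega_R$ the balls $B$ centered in $B(0,2R^3)$ with radius $S\in[\rho,R^{3/2}]$ satisfy
\begin{equation}\label{kac}
\rE_z\tau_B^2\leq2\big(\sup_{z'}\rE_{z'}\tau_B\big)^2\leq Ce^{2L^{0.96}}S^4 .
\end{equation}

\emph{2. The effective diffusivity.} For the \emph{original} process, define
\[
\mathcal T(S)=S^{-2}\,\EE\,\rE_{(0,0)}\big[\tau^*(0,S)\wedge S^3\big].
\]
By Lemma~\ref{mom}(iii), if $|p|\leq h/2$, then
\begin{equation}\label{agree}
\rP_z(\text{a reset occurs before time }R^5)\leq CR^5e^{-ch^2}\leq R^{-10}.
\end{equation}
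Let $R\leq S\leq R^{3/2}$. On $\Omega_R$, \eqref{kac} and \eqref{agree} show that the inner expectation in $\mathcal T(S)$ is within $S^{3/2}$ of the mean of $\tau^*(0,S)$ for the truncated process. The complement of $\Omega_R$ contributes at most $S\,\PP(\Omega_R^c)$ to $\mathcal T(S)$.

We use \eqref{step} when $S=R$. When $R^{1+\kappa}\leq S\leq R^{1+2\kappa}$, we use \eqref{step} and Lemma~\ref{clock}, in which $\chi\leq CR^{-\kappa}$. In both cases
\[
|\mathcal T(S)-m_R|\leq CR^{-\kappa/2}.
\]
If $R\leq R'\leq R^{1+\kappa/2}$ are dyadic, the value $S=R^{1+2\kappa}$ is admissible for both, so $|m_R-m_{R'}|\leq CR^{-\kappa/2}$. Summing along a sequence of scales whose logarithms grow geometrically, we find a limit $m_\infty$ with
\begin{equation}\label{rate}
|m_R-m_\infty|+|\mathcal T(R)-m_\infty|\leq CR^{-\kappa/2}.
\end{equation}
Comparing \eqref{mR} and \eqref{rate} for one large $R$ gives $c\leq m_\infty\leq C$. We set
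\[
\bar a=\frac{7}{12\,n\,m_\infty}.
\]

\emph{3. The invariance principle.} Given a large $S$, choose a dyadic $R$ with $R^{1+\kappa}\leq S\leq R^{1+2\kappa}$, and let $\omega\in\Omega_R$. Concatenate the steps of part 1, let $T_i$ be the end of the $i$th step, and consider $i\leq N=\lceil tS^2/R^2\rceil$ for a fixed $t$. All these steps start in $B(0,R^3)$.

During a step the particle moves by at most $2R=o(S)$. The conditional means of the increments add up to at most $NR^{1-4\kappa}=o(S)$. Their conditional covariances are $(\frac7{12n}I+o(1))R^2$. By \eqref{step}, \eqref{kac}, \eqref{rate} and Doob's inequality,
\[
\rE_z\max_{i\leq N}|T_i-i\,m_\infty R^2|\leq CNR^{2-\kappa/2}+CN^{1/2}R^2e^{L^{0.96}}=o(S^2).
\]
The martingale central limit theorem \cite[Theorem 7.1.4]{EK} therefore shows that $S^{-1}x_{S^2\cdot}$ converges in law to $\bar a^{1/2}W$. By \eqref{agree}, the same holds for the original process.

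This argument applies along any sequence of systems, scales $S\to\infty$ and media $\omega\in\Omega_R$ for which $\bar a$ converges. That gives the uniformity assertions. The almost sure assertions follow from the Borel--Cantelli lemma, since $\PP(\Omega_R^c)$ is summable over dyadic $R$. For Theorem~\ref{large} we undo the scaling \eqref{scale}, which does not change $\bar a$.

\emph{4. The limits of $\bar a$.} Given a continuous path, the exit time from $B(0,s)$, truncated at $R^3$, is a continuous functional at that path for all but countably many $s$. Since $\xi$ has a density, Lemma~\ref{sk} shows that $\mathcal T(R)$ is continuous at $\mu=0$ for each $R$. By \eqref{rate}, so is $m_\infty$.

For type II, let $k\to\infty$ while the mass converges. By Lemma~\ref{aver} below, $\mathcal T(R)$ tends to its value for the constant friction $\av$. That system also satisfies \eqref{rate}, and its effective diffusivity is $\av^{-2}$. Hence $\bar a\to\av^{-2}$.
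\end{proof}

It remains to exclude deep traps. We do so by offering the particle many independent escape routes.

\begin{proof}[Proof of Lemma~\ref{traps}]
By Theorem~\ref{exit} and a union bound, the estimate on $\cE_h$ fails with probability at most $R^C\exp(-\delta^4\log^4\rho)\leq\exp(-cL^{4/3})$.

\emph{1. Good rays.} Put $\alpha=L^{-0.55}$. Since $n\geq3$, there are at least $cL^{1.1}$ unit vectors at mutual distance at least $20\alpha$. For such a vector $e$ and for $y\in\Z^n$, define
\[
t_0=L^{0.9},\qquad t_{j+1}=t_j+s_j,\qquad y_j=y+t_je,
\]
where $s_j$ is the dyadic number in $(\alpha t_j/2,\alpha t_j]$. Stop at the first $J$ with $t_J>4\rho$. Then $J\leq C\alpha^{-1}\log\rho\leq L^{0.9}$, and $L^{0.35}/2\leq s_j\leq\rho$ for $j<J$.

Call the ray \emph{good} if $\cD_\infty(B(y_j,s_j))\leq\eta_1$ for all $j<J$, where $\eta_1=\eta_1(n)$ is small. Each dyadic value $s$ occurs at most $C/\alpha$ times among the $s_j$. By Theorem~\ref{exit} with truncation level $s^{2/3}$ and by Lemma~\ref{transfer}, a ray is good with probability at least $1/2$.

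Balls on different rays from $y$ are at distance at least $8\alpha t_0>2\Theta$, so these rays are independent. Hence, outside an event of probability $R^C2^{-cL^{1.1}}$, every $y\in\Z^n\cap B(0,2R^4)$ has a good ray.

\emph{2. Following a good ray.} Start the original process from a slow state in $B(y_j,s_j/2)$. The harmonic extension of $g=(s_j/4-|\cdot-y_{j+1}|)_+$ from $\partial B(y_j,s_j)$ is at least $cs_j$ on $B(y_j,s_j/2)$. If $\eta_1$ is small, the particle therefore leaves $B(y_j,s_j)$ within $s_j/4$ of $y_{j+1}$ with probability at least $c$.

By Lemma~\ref{transfer} and Lemma~\ref{mom}(i), the following holds except with probability $o(1)$. The momentum stays below $s_j^{0.6}$ until this exit. The particle then becomes slow after moving less than $s_j/4$, with momentum staying below $s_j^{2/3}\leq h$. So, with probability at least $c$, the truncated process reaches a slow state in $B(y_{j+1},s_j/2)$ without leaving $B(y_j,2s_j)$.

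From a slow state in the cell $y+[0,1)^n$, at most $3t_0$ applications of \eqref{cycle} along a straight segment bring the particle to a slow state within $1/4$ of $y_0$. Altogether, with probability at least $q=\exp(-CL^{0.9})$, the particle reaches distance $3\rho$ from $y$, and does not visit the cell after the first $C$ of these applications.

\emph{3. The scale $\rho$.} Let $|x|\leq R^4$. Put $\vartheta_0=\varsigma$, and let $\vartheta_{i+1}$ be the first slow time after $\vartheta_i+1$. By part 2, for each cell, the mean number of $i$ such that $\vartheta_i<\tau(x,\rho)$ and $x_{\vartheta_i}$ is in the cell is at most $C/q$. Lemmas~\ref{mom}(i) and \ref{steer} give
\[
\rE_z\tau(x,\rho)\leq Ch+C\rho^n/q\leq e^{L^{0.95}}.
\]
Also $\rE_z\tau(x,\rho)\geq c$. Indeed, with probability at least $1/2$ the particle becomes slow within distance $\rho/2$, and then \eqref{cycle} applies.

\emph{4. Larger scales.} Let $k$ be dyadic and comparable to $\rho^{\delta/2}$. Apply Lemma~\ref{clock} with the steps $\tau(x,r)$, $r=\rho k^i$, and with $S=kr$. Here $\chi\leq C\rho^{-\delta/2}$. So the upper and lower bounds on $S^{-2}\rE_z\tau(x,S)$ deteriorate by a factor at most $2$ at each application, while the radius of the region where they hold decreases by $S$. At most $CL^{2/3}$ applications reach the scale $R^2$. Intermediate radii cost a further factor $k^2$ by monotonicity. This proves \eqref{crude}.
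\end{proof}

\section{The proof of Theorem \ref{exit}}

We combine an induction step with a starting estimate. The first is proved in this section and the second in Section~6.

\begin{prop}\label{ind}
There is $\ep_0>0$ such that the following holds for every system and every finite $h\geq2$. If $\ep\leq\ep_0$, $r\geq\Theta$ and $\cH_h(r,\ep)$ holds, then $\cH_h(r',\ep^{1.15})$ holds for all dyadic $r'\in[r\ep^{-400},r\ep^{-1000}]$.
\end{prop}

\begin{prop}\label{start}
Let $\ep\in(0,1)$. Under the assumptions of Theorem~\ref{small}, respectively Theorem~\ref{large}, for every large dyadic $r$ there is $\mu_0>0$ such that $\cH_\infty(r,\ep)$ holds for the systems corresponding to $\mu\leq\mu_0$, respectively $\mu\geq1/\mu_0$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{exit}]
Decrease $\ep_0$ if necessary. Choose a dyadic $r_0\geq\ep_0^{-4000}$ and $\mu_0$ so that $\cH_\infty(r_0,\ep_0/2)$ holds, and put $h_0=r_0^{3/4}$. Let $\ep_{j+1}=\ep_j^{1.1}$, and let $r_{j+1}$ be the smallest dyadic number not less than $r_j\ep_j^{-400}$. Then $r_j\geq\ep_j^{-4000}$ for all $j$.

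We claim that $\cH_h(r_j,\ep_j)$ holds for all $h\in[h_0,r_j^{3/4}]$. For $j=0$ this follows from Lemma~\ref{transfer}. Assume it for $j$, and let $r'\in[r_j\ep_j^{-400},r_j\ep_j^{-1000}]$ be dyadic. Proposition~\ref{ind} gives $\cH_h(r',\ep_j^{1.15})$ for $h\in[h_0,r_j^{3/4}]$.

Since $r'\leq r_j^{5/4}$, we have $(\Lambda r')^{0.55}\leq r_j^{3/4}$. Two applications of Lemma~\ref{transfer} thus pass from the level $r_j^{3/4}$ to any level $h\in[r_j^{3/4},(r')^{3/4}]$, at the cost of an error $C\ep_j^{400}$. Hence $\cH_h(r',\ep_{j+1})$ holds for all $h\in[h_0,(r')^{3/4}]$, which proves the claim.

The admissible values of $r'$ include all dyadic numbers in $[r_{j+1},r_{j+2}]$. Since $\log r_{j+2}\leq\log r_0+C\log(1/\ep_j)$, the theorem follows.
\end{proof}

From now on in this section $h<\infty$ is fixed and is dropped from the notation. The next two lemmas concern a fixed medium. The first passes from steps to exit distributions, allowing for one small region about which nothing is known.

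\begin{lem}\label{coarse}
Let $B$ be a ball of radius $R$, and let $A$ be a ball of radius $\varrho\geq r$. If there is an $(r,\ep)$-step from every state in $B\setminus A$, then
\[
\cD(B)\leq C_1\chi^{1/7},\qquad\text{where }\chi=\ep R/r+\varrho/R\ \text{ and }\ C_1=C_1(n).
\]
\end{lem}

\begin{proof}
Since $\cD\leq2$, we may assume that $\chi$ is small. Enlarging $\varrho$ by a constant factor, we may also assume that $r/\varrho$ is small. Let $B=B(0,R)$ and $A=B(y,\varrho)$. From a state in $B\setminus A$ take the given step, and call it ordinary. From a state in $A$, run the process until it leaves $B(y,2\varrho)$, and call this step special. Stop at the end of the step during which the particle leaves $B$. The final position is within $4\varrho$ of $x_{\tau_B}$.

By Taylor's formula, an ordinary step changes the mean of a smooth function $f$ by
\begin{equation}\label{taylor}
\frac{\rE|Y|^2}{2n}\Delta f(x)+O\Big(\ep r|Df(x)|+\ep r^2|D^2f(x)|+r^3\sup_{B(x,2r)}|D^3f|\Big).
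\end{equation}
Suppose that $A$ meets $B$, and take $f=|x-y|^{-1/2}$, so that $\Delta f\leq-\frac14|x-y|^{-5/2}$. For $x\in B\setminus A$ and $t=|x-y|$, the quantity \eqref{taylor} is at most
\[
r^2t^{-5/2}(-c+C\ep t/r+Cr/t)\leq0 .
\]
So after each special step the probability of another one is at most $2^{-1/2}$. The mean number of special steps is thus bounded. An ordinary step increases the mean of $|x|^2$ by at least $r^2/32$, and a special step changes it by at most $CR^2$. Hence the mean number of ordinary steps is at most $C(R/r)^2$.

Let $g$ be $1$-Lipschitz on $\partial B$, and put $s=\chi^{2/7}$ and $f(x)=\bar g((1-s)x)$. Then $f$ is harmonic on $B(0,(1+s/2)R)$, which contains all the steps, and there $|D^if|\leq Cs^{-3}R^{1-i}$ for $1\leq i\leq3$. Summing \eqref{taylor} and the contributions of the special steps gives $|H_Bf(z)-f(x)|\leq Cs^{-3}\chi R$. By \eqref{half}, $|f-\bar g|\leq Cs^{1/2}R$ on $\ol B$. The lemma follows.
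\end{proof}

\begin{lem}\label{reg}
Let $B=B(y,R)$ and $B'=B(y,R')$, where $R'\in\{R/4,R/2\}$, and let $0<s\leq1/4$. Suppose that $\osc_{\ol B(y',sR)}H_Bf\leq\upsilon$ for all $y'\in\partial B'$ and all $0\leq f\leq1$. Then
\[
\cR(B)\leq2\upsilon+\cD(B')/s .
\]
\end{lem}

\begin{proof}
Let $u=H_Bf$. For $x\in\partial B'$ put
\[
g(x)=\inf\big\{u(x',p')+|x-x'|/(sR):\ x'\in\partial B',\ |p'|<h\big\}.
\]
Then $0\leq g\leq1$, $g$ has Lipschitz constant $1/(sR)$, and $0\leq u-g\leq\upsilon$ on $\partial B'$. Since $u=H_{B'}u$, we get $|u-\bar g|\leq\upsilon+\cD(B')/(2s)$ in $B'$. Now apply \eqref{C0} to $\bar g$.
\end{proof}

We can now fix the constants.
\begin{itemize}
\item $K$ is dyadic, with $(C_0+1)/K\leq K^{-7/8}$ and $K^{3/4}\geq4$.
\item $\eta\leq1/(32K^3)$ is small enough for part 1 of the proof of Lemma~\ref{conc} below.
\item $\Lambda\geq16K$ is dyadic, with $C_1(2/\Lambda)^{1/7}\leq\eta$.
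\end{itemize}

If $B=B(y,s)$ is regular and $u$ is bounded, then $\osc_{\ol B(y,s/K)}H_Bu\leq K^{-7/8}\osc_{\ol B}u$. This has two consequences. First, Lemma~\ref{reg} with $s=1/(16K^2)$ and $\upsilon=K^{-7/4}$ gives, in the notation of that lemma,
\begin{equation}\label{up}
\left\{\begin{minipage}{0.8\textwidth}
if $\cD(B')\leq\eta$, and the balls $B(y',R/16)$ and $B(y',R/(16K))$ are regular for all $y'\in\partial B'$, then $\cR(B)\leq1/K$.
\end{minipage}\right.
\end{equation}

Second, let $|u|\leq1$ and $\gamma\geq0$, and let $u(z_t)+\gamma t$ be a martingale until $\tau(y,S)$. Suppose that the balls $B(y,s)$ with dyadic $s\in[r,S]$ are regular and satisfy $\gamma\sup_z\rE_z\tau(y,s)\leq(s/S)^2$. Then
\[
\osc_{\ol B(y,s/K)}u\leq K^{-7/8}\osc_{\ol B(y,s)}u+(s/S)^2,
\]
and iteration yields
\begin{equation}\label{holder}
\osc_{\ol B(y,s)}u\leq C(s/S)^{7/8}\qquad\text{for }r\leq s\leq S .
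\end{equation}

\begin{proof}[Proof of Lemma~\ref{conc}]
Put $\gamma=0$ in the first case. For $R'\in[R/2,R]$, let $u$ be defined like $F$, but with $\tau(y,R')$ in place of $\tau^*$. Thus $F$ is the average of $u$ over $R'$. On $\cA$ we have $|u|\leq1$, and $u(z_t)+\gamma t$ is a martingale until $\tau(y,R')$. By \eqref{holder}, $|F(z)-F(y,0)|\leq C\ell^{-7/8}$ for $|x-y|\leq nr$. So it suffices to estimate $F(y,0)$, which we now write as $F(\omega)$.

Group the variables into blocks $\omega^j=(\omega_i)_{i\in rj+[0,r)^n}$, $j\in\Z^n$. The block $\omega^j$ affects the coefficients only in $I_j=\ol B(rj,4nr)$. Let $O_j=B(rj,16nr)$. Only those $j$ for which $I_j$ meets $B(y,R)$ matter.

\emph{1. Visits to a block.} Let $\omega\in\cA$, $\beta=n-17/8$ and $f(x)=|x-rj|^{-\beta}$. From a position $x\in B(y,R)$ with $|x-rj|>8nr$, run the process until it leaves $B(x,s)$, where $s$ is the dyadic number in $(|x-rj|/8,|x-rj|/4]$. This ball is regular and does not meet $I_j$.

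Since $0<\beta<n-2$, the mean of $f$ over $\partial B(x,s)$ is at most $(1-c)f(x)$. The mean under the exit distribution differs from it by at most $C\eta f(x)$. For small $\eta$, therefore, $f$ is a supermartingale along these successive exits. It follows that, from $x$, the particle reaches $I_j$ before $\tau(y,R)$ with probability at most $(8nr/|x-rj|)^\beta$. On $\partial O_j$ this bound equals $2^{-\beta}$.

Hence, starting from $(y,0)$, the mean number of passages from $I_j$ to $\partial O_j$ begun before $\tau(y,R)$ is at most $C(1+|j-y/r|)^{-\beta}$.

\emph{2. Changing the medium.} Let $\omega,\omega'\in\cA$ and $J=\{j:\omega^j\neq\omega'^j\}$. Take the function $u$ of the medium $\omega$, and run the particle in the medium $\omega'$ until $\tau(y,R')$. Whenever the particle is in $\bigcup_{j\in J}I_j$, select an index $j\in J$ with $x_t\in I_j$ and wait until it leaves $O_j$ or $B(y,R')$. Call this a visit to $j$.

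Between visits the two media agree along the path, so $u(z_t)+\gamma t$ is a martingale. By \eqref{holder} in the medium $\omega$, a visit to $j$ changes $u(z_t)$ by at most
\[
C\Big(1+\frac{\big|R'-|rj-y|\big|}{r}\Big)^{-7/8}.
\]
Near the boundary of $B(y,R')$ this is just the bound $|u|\leq1$. The mean increase of $\gamma t$ during a visit is at most $C\ell^{-2}$. The average of the last display over $R'$ is at most $C\ell^{-7/8}$. Using part 1 in the medium $\omega'$, we obtain
\begin{equation}\label{lip}
|F(\omega)-F(\omega')|\leq\sum_{j\in J}w_j,\qquad w_j=C\ell^{-7/8}(1+|j-y/r|)^{-\beta}\,\mathbf 1_{\{|j-y/r|\leq2\ell\}} .
\end{equation}
Because $n\geq3$, we have $2\beta\geq n-5/4$, and so
\[
\sum_jw_j^2\leq C\ell^{-7/4}\ell^{5/4}=C\ell^{-1/2}.
\]

\emph{3. Concentration.} The bounded differences inequality \cite{McD} states the following. If $G$ is a function of independent variables which changes by at most $w_j$ when the $j$th variable is changed, then $\PP(\pm(G-\EE G)\geq t)\leq\exp(-2t^2/\sum w_j^2)$ for $t\geq0$.

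Apply it to the distance from a set $A_1$ in the weighted Hamming metric $\sum_jw_j\mathbf 1_{\{\omega^j\neq\omega'^j\}}$. If $A_2$ is at distance at least $t$ from $A_1$, the two tail bounds together give
\[
\PP(A_1)\PP(A_2)\leq\exp\Big(-t^2\Big/\sum w_j^2\Big).
\]
By \eqref{lip}, we may take $A_1=\cA\cap\{F\leq m\}$ and $A_2=\cA\cap\{F\geq m+t\}$. Here $\PP(A_1)\geq1/4$. The lower tail is handled in the same way, and the choice $t=\ell^{-1/8}$ gives the estimate.

Finally, each $\phi\in\mathcal P$ changes sign under some signed permutation. By \eqref{a3} and \eqref{a4}, $F$ and $-F$ then have the same law, so $0$ is a median.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{ind}]
Let $t=\log(1/\ep)$ and $B^*=B(0,r\ep^{-1001})$. Call $B(y,R)$ \emph{interior} if $B(y,100R)\subset B^*$. Let $\hat r$ be the smallest dyadic number not less than $r\ep^{-1/2}$, and let $S_0$ be the largest dyadic number not exceeding $r\ep^{-3/4}$. Let $\cA(S)$ be the event that all interior balls with dyadic radius in $[\hat r,S]$ are regular. Throughout, $\ep$ is as small as needed.

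\emph{1. Absorbing one bad region.} Call the cube $rj+[0,r]^n$ bad if the corresponding translate of the event in $\cH_h(r,\ep)$ fails. Cubes at distance more than $(2\Lambda+2)r$ are independent. Hence, outside an event of probability $\ep^{-C}e^{-2t^4}$, all bad cubes that meet $B^*$ lie in one ball $A$ of radius $Cr$. We show that $\cA(S_0)$ then holds.

There is an $(r,C\ep)$-step from every state in $B^*\setminus A$. Consider first the interior balls that do not meet $A$. Those with dyadic radius in $[r,\Lambda r]$ are regular. For radii in $(\Lambda r,S_0]$, Lemma~\ref{coarse} applies with $\varrho=r$ and $\chi\leq C\ep^{1/4}+1/\Lambda\leq2/\Lambda$, and gives $\cD\leq\eta$. By \eqref{up} and induction on the radius, these balls are regular too.

Now let $B(y,R)$ be any interior ball with dyadic $R\in[\hat r,S_0]$. Lemma~\ref{coarse}, with $\chi\leq C\ep^{1/4}$, gives $\cD\leq\eta$ for the concentric balls of radii $R$, $R/2$ and $R/4$. One of the spheres $\partial B(y,R/2)$ and $\partial B(y,R/4)$ is at distance more than $R/16$ from $A$. Applying \eqref{up} with that sphere shows that $B(y,R)$ is regular. Thus
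\[
\PP(\cA(S_0)^c)\leq\ep^{-C}e^{-2t^4}.
\]

\emph{2. Going up in scale.} Let $S\geq S_0$ be dyadic, and suppose that $\PP(\cA(S))\geq3/4$. Apply Lemma~\ref{conc} on $\cA(S)$, with the scales $\hat r$ and $R_1=S/\Lambda$, for all $\phi\in\mathcal P$ and all $y\in\hat r\Z^n$ such that $B(y,102R_1)\subset B^*$. There are at most $\ep^{-C}$ such points, and $\ell=R_1/\hat r\geq\ep^{-1/5}$. So, outside an event of probability
\[
\pi=\ep^{-C}\exp(-c\,\ep^{-1/20}),
\]
there is on $\cA(S)$ an $(R_1,C\ell^{-1/8})$-step from every state in every interior ball of radius at least $2R_1$.

For interior balls of radius $2S$, Lemma~\ref{coarse} then applies with $\chi\leq2/\Lambda$ and gives $\cD\leq\eta$. By \eqref{up} these balls are regular. Hence $\PP(\cA(S)\setminus\cA(2S))\leq\pi$.

There are at most $Ct$ relevant values of $S$. By induction, the condition $\PP(\cA(S))\geq3/4$ holds for all of them. Consequently, outside an event of probability
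\[
\ep^{-C}e^{-2t^4}+Ct\pi\leq\exp\big(-(1.15\,t)^4\big),
\]
all interior balls with dyadic radius at least $\hat r$ are regular, and the steps above exist for every dyadic $R_1\geq S_0/\Lambda$.

\emph{3. The improved accuracy.} On this event, consider an interior ball with dyadic radius $R\geq r\ep^{-400}/2$, so that $R/\hat r\geq\ep^{-399}$. Choose $R_1=\ell\hat r$ with $\ell$ within a factor $2$ of $(R/\hat r)^{16/17}$. In Lemma~\ref{coarse} we then have
\[
\chi\leq C\ell^{-1/8}R/R_1+R_1/R\leq C\ell^{-1/16}\leq C\ep^{23},
\]
and therefore $\cD\leq\ep^3$.

If $R\geq r\ep^{-400}$, apply Lemma~\ref{reg} with $R'=R/2$ and $s=\ep^{3/2}$. By \eqref{holder} we may take $\upsilon=Cs^{7/8}$, and we obtain $\cR\leq C\ep^{21/16}\leq\ep^{1.15}$. All the balls that appear in $\cH_h(r',\ep^{1.15})$ are interior, so the proof is complete.
\end{proof}

\section{The initial scale}

Weak convergence of the trajectories does not control $\cR$, which is a total variation distance. We also need a continuity estimate that is uniform in the mass.

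We use the following result of Golse, Imbert, Mouhot and Vasseur \cite[Theorem 3 of the arXiv version]{GIMV}. Let $V$ be a weak solution of
\[
v\cdot D_xV=\operatorname{div}_v(AD_vV)+G\cdot D_vV+F,
\]
where $A$ is uniformly elliptic and $A,G,F$ are bounded. Then the interior H\"older norm of $V$ is at most $C(\|V\|_{L^2}+\|F\|_{L^\infty})$. The constant and the exponent depend only on the dimension, the domains and the bounds on $A$ and $G$.

Since $a$ does not depend on $p$, this applies to $\cL^\mu V=F$ on bounded sets, with $v=-p/\mu$, when $\mu$ is bounded away from $0$. The functions to which we apply it are smooth by H\"ormander's theorem. In this section $h=\infty$.

\begin{lem}\label{equi}
For every $\delta>0$ there are $s,\mu_2>0$ with the following property. Assume \eqref{a1}, \eqref{a2} and $0<\mu\leq\mu_2$. If $0\leq u\leq1$ and $u(z_t)$ is a martingale until $\tau(y,2)$, then $|u(z)-u(z')|\leq\delta$ for all slow states $z,z'$ in $B(y,s)$.
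\end{lem}

\begin{proof}
Let $\mathbf e$ be an independent exponential time with rate $\nu$. For Borel $0\leq f\leq1$, put $U(z)=\rE_zf(z_{\mathbf e})$. If $f=u$ on $\ol B(y,1)$, then $|u(z)-U(z)|\leq\rP_z(\tau(y,1)\leq\mathbf e)$. By Lemma~\ref{sk}, this is at most $\delta/4$ for slow states in $B(y,1/2)$, provided $\nu$ is large and $\mu$ is small. So it suffices to prove that
\[
[U]:=\sup_{z,z'\text{ slow}}\frac{|U(z)-U(z')|}{(|x-x'|+\sqrt\mu)^{1/2}}\leq C_\nu\qquad\text{for }0<\mu\leq1 .
\]
This is a total variation bound, so we may assume that $f$ is smooth and compactly supported. We use a blow-up argument in the manner of Simon \cite{Si}.

Suppose that $[U_i]\to\infty$ along a sequence of coefficients, masses $\mu_i$ and functions $f_i$. Choose slow states $z_i,z_i'$ at which the quotient is at least $[U_i]/2$. Then $s_i=|x_i-x_i'|+\sqrt{\mu_i}\to0$. Move $x_i$ to the origin and rescale by $s_i$ as in \eqref{scale}. The new masses are $m_i=\mu_i/s_i^2\leq1$. The new coefficients satisfy \eqref{a1} and \eqref{a2}. Along a subsequence they converge locally uniformly to constants, with vanishing force and $D\lam\to0$, and $m_i\to m$.

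In the new variables, let
\[
V_i=\frac{U_i-U_i(z_i)}{[U_i]\,s_i^{1/2}} .
\]
Then $|\cL^{m_i}V_i|\leq\nu s_i^{3/2}/[U_i]\to0$. Moreover $V_i(z_i)=0$ and $|V_i(z_i')|\geq1/2$, and the states $z_i,z_i'$ remain bounded. By the definition of $[U_i]$ and Lemma~\ref{mom}(i), for every state $z$ and every slow state $z'$,
\begin{equation}\label{growth}
|V_i(z)-V_i(z')|\leq\big(|x-x'|+C|p|+\sqrt{m_i}\big)^{1/2}+o(1)|p| .
\end{equation}

If $m=0$, then by \eqref{growth} a subsequence converges to a H\"older continuous function $V(x)$, in the sense that $V_i(x_i,p_i)\to V(x)$ whenever $(x_i,p_i)\to(x,0)$. By Lemmas~\ref{mom}(ii) and \ref{sk}, $V$ is invariant under the semigroup of a nondegenerate Brownian motion.

If $m>0$, then the H\"older estimate quoted above gives a locally uniform limit $V(x,p)$. It is invariant under the semigroup of a Langevin equation with constant coefficients and no force.

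In both cases $V$ is not constant, and $|V(z)|\leq C(1+|z|)^{1/2}$. The limit process is Gaussian. At a large time $t$ its position has covariance of order $t$ and, when $m>0$, its momentum has covariance of order $1$. For two given starting states the covariances agree, the mean positions differ by $O(1)$, and the mean momenta differ by $O(e^{-ct})$. The relative density of the two laws is therefore $1+O(t^{-1/2})$ in $L^2$, while $V$ has $L^2$ norm $O(t^{1/4})$ under them. By the Cauchy--Schwarz inequality, $|V(z)-V(z')|=O(t^{-1/4})$. So $V$ is constant, a contradiction.
\end{proof}

For large masses, the small mass approximation is replaced by averaging. By the ergodic theorem, on an event $\Omega_0$ of full probability, $\lam(k\,\cdot)\to\av$ weakly-$*$ in $L^\infty(\R^n)$ as $k\to\infty$.

\begin{lem}\label{aver}
Let $\omega\in\Omega_0$. Consider systems of type II with $k\to\infty$, masses $m_k\to m$ and convergent initial states. The processes converge in law to the Langevin process with mass $m$ and constant friction $\av$.
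\end{lem}

\begin{proof}
Put $f_k=\lam(k\,\cdot)-\av$ and $G_k(t)=\int_0^tf_k(x_s)p_s\,ds$. Let $\ol\rP_k$ be the law of the process with the same mass and initial state, but with friction $\av$. Under $\ol\rP_k$, the pair $(z_s,z_{s'})$ is a nondegenerate Gaussian vector for $0<s<s'$, and its parameters converge. Since $f_k\otimes f_k\to0$ weakly-$*$, expanding the square and using dominated convergence shows that $G_k(t)\to0$ in $L^2(\ol\rP_k)$.

By Girsanov's theorem and Lemma~\ref{mom}, the entropy of the true law on $[0,T]$ relative to $\ol\rP_k$ is bounded. Hence $G_k(t)\to0$ in probability under the true law as well. The convergence is uniform on $[0,T]$, because the Lipschitz constants of the $G_k$ are tight. Finally, the true process solves the linear equation with friction $\av$ and the additional forcing $-dG_k/m_k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{start}]
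Let $\mathcal B_r$ be the family of balls in the statement $\cH_\infty(r,\ep)$, and let $\pi=\exp(-\log^4(1/\ep))$.

\emph{1. Zero mass.} If $r$ is large, then with probability at least $1-\pi/2$ every $B=B(y,R)\in\mathcal B_r$ has the following two properties for $\mu=0$:
\begin{itemize}
\item[($\alpha$)] $\cD(B)\leq\ep/2$;
\item[($\beta$)] every solution $u:B(y,3R/4)\to[0,1]$ of $\cL^0u=0$ satisfies $\osc_{\ol B(y,s)}u\leq C_0s/R+\ep/2$ for $s\leq R/16$.
\end{itemize}

To see ($\alpha$), divide lengths by $r$. The balls and their $1$-Lipschitz boundary data, taken modulo constants, then form a compact family. So there are finitely many harmonic polynomials, independent of $r$, such that each datum is uniformly close to one of them on its sphere. Apply (H)(a) to these polynomials in $B(0,(\Lambda+n)r)$, and use the maximum principle.

For ($\beta$), use \eqref{C0} and (H)(b) in $B(y',R/2)$. Here $y'$ is within $r/8$ of $y$ and is taken from a set of boundedly many lattice points. In particular, $\cH_\infty(r,\ep)$ holds for $\mu=0$.

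\emph{2. Small mass.} Fix $\omega$ for which ($\alpha$) and ($\beta$) hold. We claim that
\[
\limsup_{\mu\to0}\ \sup_{B\in\mathcal B_r}\cE_\infty(B)\leq\ep/2 .
\]
By Fatou's lemma, this proves the proposition for small masses.

Take $\mu_i\to0$, balls $B_i\to B=B(y,R)$, and slow states in $B_i$ whose positions converge. By Lemma~\ref{sk} the trajectories converge in law to those of $x^0$. A nondegenerate diffusion leaves $\ol B$ immediately after reaching $\partial B$, so the exit positions also converge in law. With ($\alpha$), this proves the claim for $\cD$.

For $\cR$, let $u_i=H_{B_i}f_i$ with $0\leq f_i\leq1$. By Lemmas~\ref{equi} and \ref{mom}(i), along a subsequence there is a continuous $u$ on $B(y,7R/8)$ such that $u_i(x_i,p_i)\to u(x)$ whenever $(x_i,p_i)\to(x,0)$. Let $B'=B(y,3R/4)$. By Lemmas~\ref{mom}(ii) and \ref{sk}, we may pass to the limit in $u_i=H_{B'}u_i$. Thus $\cL^0u=0$ in $B'$, and ($\beta$) proves the claim.

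\emph{3. Large mass.} First consider the constant friction $\av$. For it, ($\alpha$) and ($\beta$) hold with $\ep=0$. By part 2 and the scaling \eqref{scale},
\begin{equation}\label{const}
\cE_\infty(B(y,R))\to0\quad\text{as }R\to\infty,\ \text{ uniformly for masses in }[\mu_1/2,\mu_1].
\end{equation}
We claim that, if $r$ is large, then for every $\omega\in\Omega_0$ the systems of type II satisfy
\[
\limsup_{k\to\infty}\ \sup_{B\in\mathcal B_r}\cE_\infty(B)\leq\ep/2,
\]
uniformly in their mass. Fatou's lemma then completes the proof.

Let $k\to\infty$ along a sequence for which the masses converge and $B_k\to B=B(y,R)$. Let $u_k=H_{B_k}f_k$ with $0\leq f_k\leq1$. The H\"older estimate of \cite{GIMV} requires no bound on $D\lam$, so a subsequence converges locally uniformly on $B\times\R^n$ to a continuous $u$. By Lemma~\ref{aver}, $u=H_{B(y,R')}u$ for the constant friction process and almost every $R'<R$. Using \eqref{const} and letting $R'\uparrow R$ proves the claim for $\cR$.

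Suppose that the claim for $\cD$ fails for a sequence $r_i\to\infty$ and media $\omega_i\in\Omega_0$. By Lemma~\ref{aver} we can choose $k_i$, masses, balls and slow initial states for which the error exceeds $\ep/2$, and for which the law of $r_i^{-1}x_{r_i^2\cdot}$ is within $1/i$ of the corresponding law for constant friction. By Lemma~\ref{sk} and \eqref{scale}, a subsequence of these laws converges to that of a Brownian motion. The rescaled exit positions then converge to those of this Brownian motion, so the error tends to $0$. This is a contradiction.
\end{proof}

\end{document}
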